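\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\T}{\mathsf T}

\title{A scale-invariant stochastic heat flow in three dimensions:\\ the critical limit of directed polymers with matrix disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Partition functions of directed polymers have random scaling limits in one and two space dimensions. In three dimensions the associated stochastic heat equation is supercritical, and it is usually expected to have no nontrivial solution. We construct one for the equation with many components. We consider the polymer on $\Z^3$ whose site weights are independent $N\times N$ random matrices, with $N$ large and fixed. At an explicit, nonzero disorder strength, its partition function converges in law under diffusive scaling. The limit is a non-Gaussian stochastic flow, invariant under Euclidean motions and diffusive dilations. It is universal within a class of walks and disorder laws, and its covariance is explicit. A critical window around this disorder strength gives a one-parameter family of flows, on which dilations act by changing the parameter.
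\end{abstract}

\section{Introduction}

A \textit{directed polymer} is a random walk whose paths are reweighted by impurities scattered through space-time. Its partition function solves a discrete version of the stochastic heat equation
\begin{equation}\label{SHE}
\partial_t u=\tfrac12\Delta u+\beta\,\dot W u ,
\end{equation}
where $\dot W$ is space-time white noise. A basic question is whether $\beta$ can be tuned so that the partition function remains random on large scales. The answer depends on the space dimension $d$.
\begin{enumerate}[(I)]
\item For $d=1$, one lets $\beta$ vanish as a power of the system size. The limit is the It\^o solution of \eqref{SHE} \cite{AKQ}.
\item For $d=2$, one lets $\beta$ vanish logarithmically, inside a narrow window. The limit is the critical stochastic heat flow of Caravenna, Sun and Zygouras \cite{CSZ}; see also \cite{Tsai,DHP}.
\item For $d\geq3$, weak noise disappears on large scales. A random limit can only be sought at a disorder strength of order one.
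\end{enumerate}

The same three cases occur on diamond hierarchical lattices with branching number $b$ and segmenting number $s$. There the variance of the partition function evolves under the map $M(x)=((1+x)^s-1)/b$. The case $b<s$ was treated in \cite{ACK}. For $b=s$, Clark \cite{Clark} found the critical window, proved convergence of the moments and conjectured convergence in law, which he established in \cite{Clark2}. These limits all emanate from the fixed point $x=0$. For $b>s$ this point is attracting, and the construction stops. The map then has a second, repelling fixed point, which suggests a scale-invariant polymer at finite temperature. In the physics literature this is the roughening fixed point, studied near the marginal dimension \cite{DG,Lassig}.

In three dimensions the scalar polymer does not behave in this way. At the threshold where its second moment starts to diverge, it is still in weak disorder \cite{BS,BT,JL}. Its actual transition occurs later and is of infinite order \cite{Lacoin}. Nakayama and Nishida \cite{NN} pointed out an obstruction to scale invariance. At the second moment threshold three replicas bind on every scale, which is the Efimov effect. The diamond lattice $b=3$, $s=2$ shows the same obstruction. At the repelling fixed point the second moment stays equal to $2$, while the third evolves by $m\mapsto(m^2+26)/9$ and diverges. The prevailing expectation, recalled for instance in \cite{DHP}, is that \eqref{SHE} has no solution at all for $d\geq3$.

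We show that the scale-invariant limit does exist in $d=3$ when $u$ has sufficiently many components and $\dot W$ is a matrix of independent noises. We prove convergence in law, universality and non-Gaussianity. To our knowledge, this is the first construction of a non-Gaussian scale-invariant limit for a supercritical stochastic heat equation with a local operator and uncorrelated noise. The scale-invariant equations in $d\geq3$ of \cite{MT,DHL} have noise with covariance $|x|^{-2}$, which makes them critical. Polymers with complex weights go back at least to \cite{CD}, and a matrix stochastic heat equation in $d=1$ is studied in \cite{KLD}.

\subsection{The model, the critical window, and the main theorem}

\noindent\textbf{(a). The walk and the disorder}\\[.15cm]
Let $p$ be a symmetric, finitely supported probability on $\Z^3$ with covariance $\nu I$. We assume that $p(0)>0$ and that the support of $p$ generates $\Z^3$. The lazy simple random walk is an example. Let $S$ be the walk with step law $p$, and let $p_k$ be the law of $S_k-S_0$. Put
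\[
q_k:=\sum_x p_k(x)^2,\qquad \Gamma:=\sum_{k\geq1}q_k<\infty .
\]
Attach to each $(k,x)\in\Z\times\Z^3$ an $N\times N$ matrix $\xi(k,x)=N^{-1/2}\omega(k,x)$. The entries of all the $\omega(k,x)$ are i.i.d., symmetric, of variance one, and with fourth moment at most $3$. Gaussian entries and random signs are both allowed.\\[.3cm]
\noindent\textbf{(b). The partition function and its rescaling}\\[.15cm]
For $k\leq l$ the partition function is the matrix
\[
Z_{k,l}(x,y):=E\Big[\big(I+\beta\xi(k+1,S_{k+1})\big)\cdots\big(I+\beta\xi(l,S_l)\big)\mathbf 1_{\{S_l=y\}}\,\Big|\,S_k=x\Big].
\]
For a large real number $n$, let $h:=(\nu n)^{-1/2}$ and $v:=h^3$. Identify $x\in\Z^3$ with the cube $h(x+[0,1)^3)$. The operator $Z^n_{s,t}$ acts on functions $\psi:\R^3\to\R^N$ by averaging over these cubes and then applying the kernel $Z_{\lfloor ns\rfloor,\lfloor nt\rfloor}$. Thus $Z^n_{s,t}Z^n_{t,u}=Z^n_{s,u}$. We write $\langle\cdot,\cdot\rangle$ for the inner product of $L^2(\R^3;\R^N)$. We write $g_t$ for the centered Gaussian density with covariance $tI$, and $G_t$ for convolution with $g_t$.\\[.3cm]
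\noindent\textbf{(c). The critical window}\\[.15cm]
Fix $r\in\R$ and choose $\beta=\beta_n$ so that
\begin{equation}\label{window}
\frac1{\beta_n^{2}}=\Gamma-\frac{r}{4\pi\nu^{3/2}\sqrt n}+o\Big(\frac1{\sqrt n}\Big).
\end{equation}
The fixed value $\beta_*:=\Gamma^{-1/2}$ corresponds to $r=0$. Define the positive function
\[
j_r(t):=4\pi\Big(\frac1{\sqrt{\pi t}}+re^{r^2t}\operatorname{erfc}(-r\sqrt t)\Big),\qquad\text{so that}\qquad \int_0^\infty e^{-\mu t}j_r(t)\,dt=\frac{4\pi}{\sqrt\mu-r}\quad(\mu>r^2).
\]

\noindent\textbf{(d). The limit theorem}

\begin{theorem}\label{Main}
There is an $N_0=N_0(p)$ such that the following holds for all $N\geq N_0$ and $r\in\R$. Under \eqref{window}, as $n\to\infty$,
\[
\langle\phi,Z^n_{s,t}\psi\rangle\quad\Longrightarrow\quad\cZ^r_{s,t}(\phi,\psi),\qquad s<t,\quad\phi,\psi\in C_c(\R^3;\R^N),
\]
in the sense of finite-dimensional distributions. The law of $\cZ^r$ depends only on $N$ and $r$, and not on $p$ or the law of $\omega$. It has the following properties.
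\begin{enumerate}[(I).]
\item The mean of $\cZ^r_{0,t}(\phi,\psi)$ is $\langle\phi,G_t\psi\rangle$. Its covariance with $\cZ^r_{0,t}(\phi',\psi')$ is
\begin{equation}\label{cov}
\frac1N\int_{0<a<b<t}\int_{\R^6}(G_a\phi\cdot G_a\phi')(x)\,j_r(b-a)\,g_{\frac{b-a}2}(y-x)\,(G_{t-b}\psi\cdot G_{t-b}\psi')(y)\,dx\,dy\,da\,db .
\end{equation}
In particular, $\cZ^r_{s,t}$ extends by continuity to test functions in $L^2\cap C_0$.
\item Variables attached to disjoint time intervals are independent. For $s<t<u$, $\phi,\psi\in C_c$, and any orthonormal basis $(e_j)$ of $L^2(\R^3;\R^N)$, we have in mean square
\[
\cZ^r_{s,u}(\phi,\psi)=\lim_{\eta\searrow0}\sum_j\cZ^r_{s,t-\eta}(\phi,G_\eta e_j)\,\cZ^r_{t+\eta,u}(G_\eta e_j,\psi).
\]
\item The law is invariant under time shifts, rigid motions of $\R^3$ and orthogonal transformations of $\R^N$. For $\lambda>0$ and $\phi_\lambda(x):=\lambda^{-3/4}\phi(x/\sqrt\lambda)$, we have, as processes,
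\[
\cZ^r_{\lambda s,\lambda t}(\phi_\lambda,\psi_\lambda)\stackrel d=\cZ^{r\sqrt\lambda}_{s,t}(\phi,\psi).
\]
In particular, $\cZ^0$ is scale invariant.
\item The flow is not Gaussian. If $\phi$ and $\psi$ are nonzero, take values along the first coordinate axis of $\R^N$, and are nonnegative there, then $\cZ^r_{s,t}(\phi,\psi)$ has a strictly positive third cumulant.
\end{enumerate}
\end{theorem}

\begin{remark}
For fixed $\beta<\beta_*$, the variance of $\langle\phi,Z^n_{s,t}\psi\rangle$ is $O(n^{-1/2})$ by \eqref{orth} and \eqref{geom} below, so the limit is deterministic. The window \eqref{window} has width inversely proportional to the spatial scale. This matches the correlation length exponent $1/(d-2)$ predicted for the roughening fixed point \cite{Lassig}. The function $j_r$ is the one that describes a point interaction in $\R^3$ \cite{AGHH}.
\end{remark}

\subsection{Further discussion}

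The limit cannot be found by expanding in powers of the noise, because every fixed order of that expansion has variance $O(n^{-1/2})$. We use moments of order at most four instead. Two replicas that meet at the same matrix are projected onto one line of $\R^N\otimes\R^N$. If they meet again, this costs nothing. If one of them changes partner, the cost is $1/N$, which suppresses the Efimov effect. Large-$N$ expansions for resonant Fermi gases \cite{NS} rest on the same observation.

We borrow two further ideas. The first is to organize collisions of replicas by their times, as in \cite{CSZmom,CZ}. The second is to prove uniqueness of the limit by a Lindeberg exchange, as in \cite{CSZ,Tsai}. Both need changes in three dimensions. Two disjoint pairs of replicas interact at no cost in $1/N$, so they must be followed simultaneously. Also, a time slab of length $\delta$ contributes a fluctuation of size $\delta^{1/4}$. A third-order expansion, slab by slab as in \cite{Tsai}, would therefore leave a total error $\delta^{-1}\delta^{3/4}$, which diverges. We show that the contribution of each slab is almost Gaussian, given the other slabs.

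The theorem concerns signed matrix weights and says nothing new about $N=1$. We have not computed $N_0$.

\subsection{Plan of the article}

Section~\ref{SecVar} contains the second moment estimates. Section~\ref{SecFour} bounds fourth moments, and is the only place where $N$ must be large. Section~\ref{SecLaw} proves Theorem~\ref{Main}. Two elementary lemmas are proved in the appendix.

Unless stated otherwise, constants $C,c$ may depend on $p$, $N$, $r$, the test functions and the time horizon. They never depend on $n$ or on the small parameters $\delta,\eta$. Estimates are asserted for $n$ large, given those parameters.

\section{Variance analysis}\label{SecVar}

We use the local limit theorem \cite{LL},
\[
\sup_x\big|(\nu k)^{3/2}p_k(x)-g_1(x/\sqrt{\nu k})\big|\to0 .
\]
It gives $\sup_xp_k(x)\asymp q_k\asymp k^{-3/2}$. Let $P_k$ denote the $k$-step transition operator, preceded by averaging over cubes when it acts on functions on $\R^3$. There it has a symmetric Markov kernel $P_k(x,y)$. By the local limit theorem, Hoeffding's inequality and Schur's test,
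\begin{equation}\label{llt}
\sup_{x,y}|P_k(x,y)-g_{k/n}(x-y)|+\|P_k-G_{k/n}\|_{2\to2}+\|P_k-G_{k/n}\|_{2\to\infty}\longrightarrow0
\end{equation}
uniformly for $k/n$ in compact subsets of $(0,\infty)$.

A \textit{chain} is a sequence $c=((k_1,x_1),\dots,(k_j,x_j))$ with $j\geq1$ and $k_1<\dots<k_j$. Its first and last points are $c^-$ and $c^+$. Put
\[
\xi_c:=\beta^j\prod_{i<j}p_{k_{i+1}-k_i}(x_{i+1}-x_i)\;\xi(k_1,x_1)\cdots\xi(k_j,x_j),\qquad w(c):=\beta^{2j}\prod_{i<j}p_{k_{i+1}-k_i}(x_{i+1}-x_i)^2 .
\]
Expanding the product that defines $Z$ gives
\begin{equation}\label{chaos}
\langle\phi,Z^n_{s,t}\psi\rangle=\langle\phi,P_{\lfloor nt\rfloor-\lfloor ns\rfloor}\psi\rangle+v\sum_cF(c^-)^\T\xi_c\,H(c^+).
\end{equation}
Here the chains have times in $(\lfloor ns\rfloor,\lfloor nt\rfloor]$, and $F(k,\cdot)=P_{k-\lfloor ns\rfloor}\phi$, $H(k,\cdot)=P_{\lfloor nt\rfloor-k}\psi$. The terms are orthogonal. For vectors $f,f',e,e'\in\R^N$,
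\begin{equation}\label{orth}
\E\big[(f^\T\xi_ce)(f'^\T\xi_{c'}e')\big]=\mathbf 1_{\{c=c'\}}\frac{w(c)}N(f\cdot f')(e\cdot e').
\end{equation}
To \textit{switch off} a set of times means to replace $\xi$ by $0$ there. This deletes from \eqref{chaos} the chains that use those times.

Let $\pi_k:=p_k^2/q_k$, a probability on $\Z^3$. Given the times of a chain, the normalized weight $w$ makes its spatial increments independent, with laws $\pi_{k_{i+1}-k_i}$. Let $u(l)$ be the total weight of the chains from $(0,0)$ that end at time $l$, and let $U(L):=\sum_{l\leq L}u(l)$. Define the measure
\[
\tau_n:=nv\sum_{c:\,c^-=(0,0)}w(c)\,\delta_{(l/n,\,hz)},\qquad\text{where }c^+=(l,z).
\]

\begin{lemma}\label{LemPair}
There are a constant $C_0$ depending only on $p$, and a constant $\Lambda=\Lambda(p,r)$, such that:
\begin{enumerate}[(i).]
\item $\sum_{l\leq L}u(l)e^{-\Lambda l/n}\leq C_0\sqrt L$ for all $L\geq1$.
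\item $e^{-\Lambda t}\tau_n(dt,dx)$ converges weakly to $e^{-\Lambda t}j_r(t)g_{t/2}(x)\,dt\,dx$.
\item Fix the first point and the times of a chain of duration at most $L$. The fraction of the weight carried by chains with $\max_i|x_i-x_1|>y$ is at most $Ce^{-cy^2/L}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Summing a geometric series gives
\begin{equation}\label{geom}
\sum_{c:\,c^-=(0,0)}w(c)e^{-\mu l+i\zeta\cdot z}=\Big(\beta^{-2}-\sum_{k\geq1}q_ke^{-\mu k}\widehat\pi_k(\zeta)\Big)^{-1}
\end{equation}
whenever $\beta^2\sum_kq_ke^{-k\operatorname{Re}\mu}<1$.

\medskip\noindent Part (i): For $0<\mu\leq2$ we have $\Gamma-\sum_kq_ke^{-\mu k}\geq c_0\sqrt\mu$, with $c_0$ depending only on $p$. Choose $\Lambda>r^2$ so large that $\beta^{-2}\geq\Gamma-\frac12c_0\sqrt{\Lambda/n}$. Now apply \eqref{geom} with $\zeta=0$ and $\mu=\Lambda/n+1/L$.

\medskip\noindent Part (ii): If $k/n\to t>0$, then $q_k/v\to(4\pi t)^{-3/2}$ and $\widehat\pi_k(h\zeta)\to e^{-t|\zeta|^2/4}$. Since $\pi_k\leq Cp_k$ and $\pi_k$ is symmetric, $1-\widehat\pi_k(h\zeta)\leq C|\zeta|^2k/n$. Dominated convergence gives, for $\operatorname{Re}\mu=\Lambda$,
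\[
\frac1{nv}\sum_kq_k\big(1-e^{-\mu k/n}\widehat\pi_k(h\zeta)\big)\longrightarrow\int_0^\infty\frac{1-e^{-(\mu+|\zeta|^2/4)t}}{(4\pi t)^{3/2}}\,dt=\frac{\sqrt{\mu+|\zeta|^2/4}}{4\pi}.
\]
Since $nv=\nu^{-3/2}n^{-1/2}$, it follows from \eqref{window} and \eqref{geom} that
\[
\int e^{-\mu t+i\zeta\cdot x}\tau_n(dt,dx)\longrightarrow\frac{4\pi}{\sqrt{\mu+|\zeta|^2/4}-r}.
\]
This is the transform of $j_r(t)g_{t/2}(x)$. L\'evy's continuity theorem applies.

\medskip\noindent Part (iii): By symmetry and $\pi_k\leq Cp_k$,
\[
\sum_x\pi_k(x)e^{\zeta\cdot x}\leq1+C\sum_xp_k(x)\big(\cosh(\zeta\cdot x)-1\big)\leq e^{C'k|\zeta|^2}.
\]
Doob's inequality for the exponential submartingales gives the claim.
\end{proof}

By part (i), $vn\,U(T_0n)$ is bounded for each fixed $T_0$. With \eqref{orth}, this gives
\begin{equation}\label{L2}
\E\langle\phi,Z^n_{s,t}\psi\rangle^2\leq C\|\phi\|_2^2\big(\|\psi\|_2^2+\|\psi\|_\infty^2\big).
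\end{equation}
In the next lemma, times are measured after rescaling, and $\phi,\psi\in C_c$.

\begin{lemma}\label{LemVar}
\begin{enumerate}[(i).]
\item Switching off $M$ time intervals of length at most $2\eta\leq1$ changes $\langle\phi,Z^n_{s,t}\psi\rangle$ by a variable with second moment at most $CM\sqrt\eta$.
\item For a scalar kernel $\kappa$, let $A(x):=\int((Z^n_{s,t})^*\phi)(y)\,\kappa(y,x)\,dy$. Then
\[
\E\int e^{|x|}|A(x)|^2dx\leq C\sup_y\int e^{|x-y|}\kappa(y,x)^2dx .
\]
This also holds for $Z^n_{s,t}\psi$ in place of $(Z^n_{s,t})^*\phi$, and with any times switched off.
\item Let $K^n$ be $Z^n_{s,t}$ with the times within $\eta$ of $s$ and of $t$ switched off. As $n\to\infty$, the covariance of $\langle A,K^nB\rangle$ and $\langle A',K^nB'\rangle$ converges, uniformly over $A,B,A',B'$ in the unit ball of $L^2$. The limit is \eqref{cov}, for an interval of length $t-s$, with the integral restricted to $\eta<a<b<t-s-\eta$.
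\end{enumerate}
\end{lemma}

\begin{proof}
Part (i): Let $J$ be a set of $m=\lceil3\eta n\rceil$ consecutive lattice times. Let $T\asymp n$ exceed both $m$ and the time horizon. Give a set of times $k_1<\dots<k_j$ the weight $\beta^{2j}\prod_i q_{k_{i+1}-k_i}$. Let $D$ be the total weight of the sets within the horizon whose last point is their only point in $J$.

The sets that meet $J$ have total weight at most $D\,U(T)/\beta^2$. On the other hand, extend the sets counted in $D$ by at most $m$ time units. The resulting sets are distinct, and each ends at one of $2m$ times. Hence $D\,U(m)/\beta^2\leq2m\,U(2T)$.

Lemma~\ref{LemPair} gives $U(2T)\leq C\sqrt n$ and $U(m)\geq c\sqrt m$. By \eqref{orth}, the chains that meet $J$ contribute at most
\[
Cv\|\phi\|_2^2\|\psi\|_\infty^2\,n\sqrt m\leq C\sqrt\eta
\]
to the variance. Sum this over the $M$ intervals.

\medskip\noindent Part (ii): Expand $A(x)$ by \eqref{chaos}, and call the supremum in the statement $\|\kappa\|^2$. The mean term contributes at most $C\|\kappa\|^2$ by the Cauchy--Schwarz inequality, since $P_k|\phi|$ has bounded exponential moments. By \eqref{orth} and $(P_k\kappa)^2\leq P_k(\kappa^2)$, the other terms contribute at most
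\[
C\|\kappa\|^2v^2\sum_cw(c)|F(c^-)|^2e^{h|x_j|},
\]
where $x_j$ is the position of $c^+$. This is at most $C\|\kappa\|^2$ by Lemma~\ref{LemPair}(i) and (iii). The other cases have the same proof.

\medskip\noindent Part (iii): Take $s=0$. By \eqref{orth}, the covariance is
\[
\frac1N\int\tau_n(dl,dz)\,\frac1n\sum_{a}\int f^n_a(x)\,e^n_{a+l}(x+z)\,dx .
\]
Here $a$ and $a+l$ range over the active times in $n^{-1}\Z$, and, up to rounding,
\[
f_a^n=P_{na}A\cdot P_{na}A',\qquad e^n_b=P_{n(t-b)}B\cdot P_{n(t-b)}B'.
\]
By \eqref{llt}, replacing $P_{na}$ by $G_a$ changes $f^n_a$ by $o(1)$ in $L^1$ and $e^n_b$ by $o(1)$ in $L^\infty$, uniformly. After this replacement, the integral over $x$ is bounded and Lipschitz in $(a,l,z)$, with constants depending only on $\eta$ and $t$. The Riemann sum in $a$ therefore converges uniformly to a bounded Lipschitz function of $(l,z)$, which vanishes for $l\geq t-2\eta$. The convergence in Lemma~\ref{LemPair}(ii) is uniform over such functions.
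\end{proof}

\section{Fourth moment analysis}\label{SecFour}

Throughout, $\theta:=21/20$. We write $\|\cdot\|_{(4)}$ for the $L^4$ norm of a random vector. The following lemma is proved in the appendix.

\begin{lemma}\label{LemConc}
Let each of $\mu_1,\dots,\mu_j$ be of the form $\mu_i=p_{k_i}$ or $\mu_i=\pi_{k_i}$, with $k_i\geq1$. Then
\[
\sup_x\,\mu_1*\dots*\mu_j(x)\leq C(k_1+\dots+k_j)^{-3/2},
\]
where $C$ depends only on $p$.
\end{lemma}

\subsection{The bound in lattice units}

\begin{proposition}\label{PropFour}
There is an $N_0(p)$ such that the following holds for $N\geq N_0$ and any fixed $T_0$. Let $T\leq T_0n$ and $m\geq1$. Let $f$ be a probability on $\Z^3$ with $\sup f\leq m^{-3/2}$, and let $\mathcal C$ be a finite set of chains with times in $(0,T]$. Let $F$ and $H$ be random $\R^N$-valued fields such that $F$, $H$ and the disorder in $(0,T]$ are independent. Suppose that
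\[
\|F(k,x)\|_{(4)}\leq(P_kf)(x)\qquad\text{and}\qquad\|H(k,x)\|_{(4)}\leq1
\]
at the first and last points, respectively, of the chains in $\mathcal C$. Put $X:=\sum_{c\in\mathcal C}F(c^-)^\T\xi_cH(c^+)$.
\begin{enumerate}[(i).]
\item $\E X^4\leq C(T/m)^\theta$.
\item If every chain in $\mathcal C$ starts by time $\sigma\in[1,T]$, then $\E X^4\leq C(\sigma/m)^3(T/\sigma)^\theta$.
\end{enumerate}
\end{proposition}

\begin{proof}
\noindent\textbf{Reduction to diagrams:} Expand $X^4$ over four chains. The matrix $\E[\xi\otimes\xi]$ is the orthogonal projection $\Pi$ onto $\sum_a\mathbf e_a\otimes\mathbf e_a$, where $(\mathbf e_a)$ is the standard basis of $\R^N$. For a pair $I\subset\{1,2,3,4\}$, let $\Pi_I$ be this projection acting on the factors $I$ of $(\R^N)^{\otimes4}$. Odd moments of $\xi$ vanish. The assumption on the fourth moment of $\omega$ gives, entry by entry,
\[
0\leq\E[\xi^{\otimes4}]\leq\Pi_{12}\Pi_{34}+\Pi_{13}\Pi_{24}+\Pi_{14}\Pi_{23}.
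\]
Replace the entries of $F$ and $H$ by their absolute values. We may then bound $\E X^4$ by a sum of nonnegative terms, in which every point of every chain is paired with the same point of another chain.

Record such a pairing as a \textit{diagram} $D$. This is a set of \textit{collisions} $(k,I)$ in which every replica occurs, and in which simultaneous collisions have disjoint pairs. Let $\Pi_D$ be the time-ordered product of the projections $\Pi_I$. Let $P(D)$ be the probability that four independent walks, each with initial law $f$, satisfy $S^i_k=S^j_k$ for all $(k,\{i,j\})\in D$. We apply H\"older's inequality to $F$ and to $H$ and sum over positions. This gives
\[
\E X^4\leq\sum_D\|\Pi_D\|\,\beta^{2|D|}P(D).
\]

Each pair belongs to one of the three matchings $12|34$, $13|24$, $14|23$. Cut $D$ into \textit{stretches}, which are maximal groups of consecutive collisions belonging to the same matching. Pairs $I,J$ from different matchings share exactly one replica. Then $\Pi_I\Pi_J\Pi_I=N^{-2}\Pi_I$, so $\|\Pi_I\Pi_J\|=1/N$. Since $\Pi_I^2=\Pi_I$, a diagram with $s$ stretches satisfies
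\begin{equation}\label{color}
\|\Pi_D\|\leq N^{1-s}.
\end{equation}

\noindent\textbf{The probability of a diagram:} Within a stretch, the collisions of one pair form a \textit{run}. A stretch has one or two runs. A run with times $k_1<\dots<k_j$ has length $k_j-k_1$ and weight $\beta^{2j}\prod_i q_{k_{i+1}-k_i}$. The runs of a given pair with a given start and with length $l$ have total weight $u(l)$.

Let stretch $i$ begin at time $a_i$ and end at time $b_i$. Put $b_0:=0$ and $\gamma_i:=a_i-b_{i-1}\geq1$. Its \textit{leading} run is the one that starts at $a_i$, with ties broken in a fixed way. A second run, if present, starts at a time $a_i'\geq a_i$. Define the \textit{state} after stretch $i$ by $\ell_0:=m$ and
\[
\ell_i:=\begin{cases}\gamma_i+b_i-a_i&\text{if the stretch has one run,}\\ 1+b_i-a_i&\text{if it has two.}\end{cases}
\]
Thus $\ell_i\leq T$ for $i\geq1$. We claim that, with $C$ depending only on $p$,
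\begin{equation}\label{peel}
\beta^{2|D|}P(D)\leq\prod_{\text{runs}}(\text{weight})\ \prod_{i=1}^s\frac C{(\ell_{i-1}+\gamma_i)^{3/2}}\prod_{i:\text{ two runs}}\frac C{(a_i'-b_{i-1})^{3/2}} .
\end{equation}

Between consecutive collisions of a run, its two walks must have equal increments. These events involve disjoint sets of steps, so they are independent. Their probabilities, together with the powers of $\beta$, give the first product. Conditionally on these events, the two walks make a common jump with law $\pi_k$ across each gap of length $k$ in a run. These jumps and all remaining steps are independent.

One constraint is left for each run: its two walks must meet at its starting time. Order these constraints by stretch, with the leading run first. For each constraint we name increments that enter it and enter no earlier constraint. Conditioning on all other increments and applying Lemma~\ref{LemConc} then removes the constraints one at a time, starting from the last.
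\begin{itemize}
\item For the leading run of stretch $1$, use the initial position of one of its walks and the steps up to $a_1$. This gives the factor $\min(m^{-3/2},Ca_1^{-3/2})$.
\item For a second run in stretch $i$, use the steps of one of its walks in $(b_{i-1},a_i']$.
\item For the leading run of stretch $i\geq2$, suppose first that stretch $i-1$ has one run. One of the two walks is not in that run. Use its steps in $(b_{i-2},a_i]$, an interval of length $\ell_{i-1}+\gamma_i$.
\item If instead stretch $i-1$ has two runs, exactly one of the two walks belongs to the leading run of stretch $i-1$. Use its jumps and steps in $(a_{i-1},a_i]$, an interval of length $\ell_{i-1}-1+\gamma_i\geq(\ell_{i-1}+\gamma_i)/2$. These do not enter the constraint of the second run of stretch $i-1$, which concerns the other two walks.
\end{itemize}
This proves \eqref{peel}. If one of the walks in a constraint has had no earlier collision, we may use its initial position instead. The factor for that constraint is then $m^{-3/2}$.

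\medskip\noindent\textbf{Summing over one stretch:} The lengths of all the runs add up to at most $2T$. At the cost of a factor $e^{2\Lambda T_0}$, we may therefore multiply the weight of each run of length $l$ by $e^{-\Lambda l/n}$. Lemma~\ref{LemPair}(i) then applies to every run.

Let $W(\ell,\Sigma)$ be the resulting factor in \eqref{peel} for a stretch $\Sigma$ that follows the state $\ell$. Let $\ell(\Sigma)$ be the new state. We show that
\begin{equation}\label{super}
\sum_\Sigma W(\ell,\Sigma)\,\ell(\Sigma)^{-\theta}\leq C_*\ell^{-\theta},\qquad\ell\geq1,
\end{equation}
where $C_*$ depends only on $p$.

There are six choices for the leading pair. The stretches with one run contribute at most
\[
C\sum_{\gamma\geq1}(\ell+\gamma)^{-3/2}\sum_{l\geq0}\frac{u(l)e^{-\Lambda l/n}}{(\gamma+l)^\theta}\leq C\sum_{\gamma\geq1}(\ell+\gamma)^{-3/2}\gamma^{1/2-\theta}\leq C\ell^{-\theta}.
\]
For stretches with two runs, let $\ell(\Sigma)\in(L/2,L]$ with $L$ a power of $2$. Each run contributes at most $C_0\sqrt L$. The sum over the start of the second run contributes at most $C\min(\gamma^{-1/2},L\gamma^{-3/2})$. These stretches therefore contribute at most
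\[
C\sum_LL^{1-\theta}\sum_{\gamma\geq1}\frac{\min(\gamma^{-1/2},L\gamma^{-3/2})}{(\ell+\gamma)^{3/2}}\leq C\sum_LL^{1-\theta}\min\big(\ell^{-1},L^{1/2}\ell^{-3/2}\big)\leq C\ell^{-\theta}.
\]
The last step uses $1<\theta<3/2$. This proves \eqref{super}.

Take $N_0\geq2C_*$. Give each stretch the factor $1/N$ from \eqref{color}, and use $1\leq(T/\ell_s)^\theta$ for the final state. Iterating \eqref{super} shows that
\begin{equation}\label{cont}
\text{the nonempty sequences of stretches following a state $\ell$ have total weight at most }(T/\ell)^\theta .
\end{equation}
Taking $\ell=m$ proves (i).

\medskip\noindent\textbf{Proof of (ii):} Now every replica has its first collision by time $\sigma$.

Suppose that the first stretch has two runs. Both start by time $\sigma$, and each starting constraint gives the factor $m^{-3/2}$. If $\ell_1\in(L/2,L]$, there are at most $\sigma\min(\sigma,L)$ choices of $(a_1,a_1')$. The runs contribute at most $CL$. By \eqref{cont}, all continuations, including the empty one, contribute at most $C(T/L)^\theta$. The total is at most
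\[
Cm^{-3}\sigma\sum_L\min(\sigma,L)\,L\,(T/L)^\theta\leq C(\sigma/m)^3(T/\sigma)^\theta .
\]

Suppose that the first stretch has one run. Then a second stretch starts by time $\sigma$. So $b_1<\sigma$, and the first stretch contributes at most $Cm^{-3/2}\sigma^{3/2}$. The leading run of the second stretch contains a walk with no earlier collision. Its constraint gives the factor
\[
m^{-3/2}\leq C(\sigma/m)^{3/2}(\sigma+\gamma_2)^{-3/2}.
\]
Applying \eqref{cont} with $\ell=\sigma$ gives the required bound.
\end{proof}

\subsection{The bound after rescaling}

From now on $N\geq N_0$. Reversing time and transposing the matrices preserves the law of the disorder. Proposition~\ref{PropFour} therefore also holds with the two ends exchanged.

\begin{corollary}\label{CorFour}
Let $\phi,\psi\in C_c$, and let $e\in\R^N$ be a unit vector.
\begin{enumerate}[(i).]
\item $\|\langle\phi,Z^n_{s,t}\psi\rangle\|_{(4)}\leq C$.
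\item Let $\bar Z$ be $Z^n_{s,t}$ with a set of times switched off that includes the last one. Let $\kappa$ be a compactly supported probability density with $\sup\kappa\leq Ca^{-3/2}$, where $\eta\leq a\leq1$. Then
\[
\|\langle\kappa e,\bar Z\psi\rangle\|_{(4)}+\|\langle\phi,\bar Z\kappa e\rangle\|_{(4)}\leq Ca^{-\theta/4}.
\]
\item Let $\eta\leq\sigma\leq2\delta$ and $\delta\leq R^2\leq1$. Let $\mathcal C$ be a set of chains lying, after rescaling, in a time interval of length $2\delta$ and in a cube of side $4R$. Suppose that either all their first times or all their last times lie in an interval of length $\sigma$. Let $F$ and $H$ be independent of each other and of the disorder in that time interval, with $\|F(c^-)\|_{(4)}\leq\alpha$ and $\|H(c^+)\|_{(4)}\leq\alpha'$ for $c\in\mathcal C$. Then
\[
\E\Big(v\sum_{c\in\mathcal C}F(c^-)^\T\xi_cH(c^+)\Big)^4\leq C(\alpha\alpha')^4R^6\delta^\theta\sigma^{3-\theta}.
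\]
\end{enumerate}
\end{corollary}

\begin{proof}
For (ii), let $f$ give each lattice cube its $\kappa$-mass, and apply Proposition~\ref{PropFour}(i) with $m\asymp an$. Part (i) is proved in the same way, with $m\asymp n$.

For (iii), we may assume by time reversal that the condition concerns the first times. Put the time origin just before them. Let $f$ be uniform on a concentric cube whose side is a large constant times $R$. Since $\delta\leq R^2$, Chebyshev's inequality gives $P_kf\geq cvR^{-3}$ on the smaller cube, at all the relevant times. Hence $v\|F(k,x)\|_{(4)}\leq C\alpha R^3P_kf(x)$. Proposition~\ref{PropFour}(ii), with $m\asymp R^2n$, gives the bound $C(\alpha\alpha')^4R^{12}(\sigma/R^2)^3(\delta/\sigma)^\theta$.
\end{proof}

\section{Convergence in law}\label{SecLaw}

We need a standard normal approximation for locally dependent sums, in the manner of \cite{Tikh}. Its proof is recalled in the appendix.

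\begin{lemma}\label{LemCLT}
Let $(X_Q)$ be finitely many centered real random variables. Suppose that each is a function of a set of independent coordinates, and that each of these sets meets at most $d_0$ of the others. Let $V$ be the variance of $\sum_QX_Q$. Then
\[
\big|\E e^{i\sum_QX_Q}-e^{-V/2}\big|\leq C(d_0)\sum_Q\E|X_Q|^3 .
\]
\end{lemma}

\subsection{Comparing two polymers}

Consider two independent systems, at scales $n$ and $n'$. They may have different walks and disorder laws. They have the same $N$ and $r$, and $N$ is large enough for both. Fix finitely many $s_\rho<t_\rho$ and $\phi_\rho,\psi_\rho\in C_c$. Put
\[
Y^n:=\sum_\rho\langle\phi_\rho,Z^n_{s_\rho,t_\rho}\psi_\rho\rangle ,
\]
and define $Y^{n'}$ in the same way from the second system.

\begin{proposition}\label{PropCompare}
$\E e^{iY^n}-\E e^{iY^{n'}}\to0$ as $n,n'\to\infty$.
\end{proposition}

\begin{proof}
Fix a small $\delta>0$, and put
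\[
\eta:=\delta^3,\qquad R:=\delta^{0.49}.
\]
Divide the time range into $M\leq C/\delta$ slabs with lengths in $[\delta,2\delta]$, so that all $s_\rho$ and $t_\rho$ are division points. In both systems, switch off the times within $\eta$ of a division point. By Lemma~\ref{LemVar}(i), this changes $Y^n$ and $Y^{n'}$ by variables with second moment at most $C\delta^{1/2}$.

\medskip\noindent\textbf{Exchanging one slab:} Each term of $Y^n$ is now built from a product of independent slab operators. Let $Y_{(j)}$ be the variable obtained by taking the first $j$ slabs from the first system and the rest from the second. We shall prove that
\begin{equation}\label{step}
\limsup_{n,n'\to\infty}\big|\E e^{iY_{(j)}}-\E e^{iY_{(j-1)}}\big|\leq C\delta^{9/8},\qquad1\leq j\leq M.
\end{equation}
Summing over $j$ then bounds the limit superior in the proposition by $C\delta^{1/8}$, and $\delta$ is arbitrary.

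Both variables in \eqref{step} have the form
\[
Y_{\rm out}+\sum_\rho\langle A_\rho,KB_\rho\rangle ,
\]
where $K$ is the operator of slab $j$ in one of the two systems. The sum is over those $\rho$ whose time interval contains the slab. The function $A_\rho$ is $\phi_\rho$ propagated through the earlier slabs of the first system. The function $B_\rho$ is $\psi_\rho$ propagated through the later slabs of the second. The variable $Y_{\rm out}$ collects the other terms. The families $(A_\rho)$ and $(B_\rho)$ are independent of each other and of $K$.

Let $\mathcal F$ be generated by the disorder outside slab $j$. Write the variable as $Y_0+\Delta$, where $Y_0$ is its conditional mean given $\mathcal F$. Put $V:=\E[\Delta^2\mid\mathcal F]$.

Each $A_\rho$ and $B_\rho$ is either deterministic or ends with an interval of length $\eta$ that has no disorder. Lemma~\ref{LemVar}(ii), applied with the transition kernel over that interval, gives
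\begin{equation}\label{AB}
\E\int e^{|x|}\big(|A_\rho(x)|^2+|B_\rho(x)|^2\big)dx\leq C\eta^{-3/2}.
\end{equation}
By \eqref{llt} and \eqref{AB}, the values of $Y_0$ for the two choices of $K$ differ by $o(1)$ in $L^1$ as $n,n'\to\infty$. By Lemma~\ref{LemVar}(iii) and \eqref{AB}, so do the two values of $V$. Thus \eqref{step} follows if we prove, for either choice of $K$, that
\begin{equation}\label{gauss}
\E\Big|\E\big[e^{i\Delta}\mid\mathcal F\big]-e^{-V/2}\Big|\leq C\delta^{9/8}.
\end{equation}

\noindent\textbf{Localizing the chains:} Expand $\Delta$ by \eqref{chaos}, with $v$ and $P_k$ now referring to the system that supplies $K$:
\[
\Delta=\sum_\rho v\sum_cF_\rho(c^-)^\T\xi_cH_\rho(c^+).
\]
Suppose that $c$ starts at time $a$ after the beginning of the slab and ends at time $a'$ before its end. Then $a,a'\geq\eta$. Each component of $F_\rho(c^-)$ is the integral of a component of $A_\rho$ against a probability density bounded by $Ca^{-3/2}$. The same holds for $H_\rho(c^+)$, with $B_\rho$ and $a'$. Corollary~\ref{CorFour}(ii) gives
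\begin{equation}\label{FH}
\|F_\rho(c^-)\|_{(4)}\leq Ca^{-\theta/4},\qquad\|H_\rho(c^+)\|_{(4)}\leq Ca'^{-\theta/4}.
\end{equation}

Cover the ball of radius $\delta^{-0.01}$ by at most $C\delta^{-3/2}$ disjoint cubes $Q$ of side $R$. Let $X_Q$ be the part of $\Delta$ coming from chains that start in $Q$ and stay within distance $R$ of their starting position. Let $X':=\Delta-\sum_QX_Q$.

The chains in $X'$ either start outside the ball or move farther than $R$. We bound their contribution to \eqref{orth} using \eqref{FH} for $H_\rho$, and using \eqref{AB} and $|P_kA_\rho|^2\leq P_k|A_\rho|^2$ for $F_\rho$. With Lemma~\ref{LemPair}(i) and (iii), this gives
\[
\E X'^2\leq C\eta^{-3}\big(e^{-\delta^{-0.01}}+e^{-cR^2/\delta}\big)\leq C\delta^{4}.
\]
By orthogonality, the conditional variance of $\sum_QX_Q$ is $V-\E[X'^2\mid\mathcal F]$.

Given $\mathcal F$, the variable $X_Q$ depends only on the disorder of slab $j$ within distance $R$ of $Q$. Lemma~\ref{LemCLT} therefore applies conditionally, with an absolute constant $d_0$. The left side of \eqref{gauss} is at most
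\begin{equation}\label{third}
C\delta^2+C\sum_Q\E|X_Q|^3 .
\end{equation}

\noindent\textbf{The contribution of one cube:} Split $X_Q$ according to $\rho$ and according to $a\in[\sigma,2\sigma)$ and $a'\in[\sigma',2\sigma')$, where $\sigma,\sigma'\in\{\eta,2\eta,4\eta,\dots\}$. There are $O(\log^2(1/\delta))$ pieces. Apply Corollary~\ref{CorFour}(iii) at the end with the shorter window, and use \eqref{FH}. Each piece has fourth moment at most
\[
C(\sigma\sigma')^{-\theta}R^6\delta^\theta\min(\sigma,\sigma')^{3-\theta}\leq CR^6\delta^\theta(\sigma\sigma')^{-\frac32(\theta-1)}\leq CR^6\delta^\theta\eta^{-3(\theta-1)}=C\delta^{3.54}.
\]
By Minkowski's inequality, $\|X_Q\|_{(4)}\leq C\delta^{0.88}$. Hence \eqref{third} is at most
\[
C\delta^2+C\delta^{-3/2}\delta^{2.64}\leq C\delta^{9/8}.
\]
This proves \eqref{gauss}.
\end{proof}

\subsection{Proof of Theorem~\ref{Main}}

Take the second system to be a copy of the first. Proposition~\ref{PropCompare} shows that the characteristic function of every finite linear combination of the variables $\langle\phi,Z^n_{s,t}\psi\rangle$ converges. These variables are tight by \eqref{L2}. They therefore converge in finite-dimensional distributions. Applying the proposition to two different systems proves universality. By Corollary~\ref{CorFour}(i), moments of order at most three also converge.

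\medskip\noindent Part (I): The mean follows from \eqref{llt}. For the covariance, apply Lemma~\ref{LemVar}(iii), and then let $\eta\searrow0$ using Lemma~\ref{LemVar}(i). The bound \eqref{L2} extends both $\cZ^r$ and the convergence in law to test functions in $L^2\cap C_0$.

\medskip\noindent Part (II): Independence holds before the limit is taken. For the composition rule, put
\[
A^n:=G_\eta(Z^n_{s,t-\eta})^*\phi,\qquad B^n:=G_\eta Z^n_{t+\eta,u}\psi .
\]
Apply Lemma~\ref{LemVar}(ii) to $g_\eta$ and to its partial derivatives. It shows that $\E\int(e^{|x|}|A^n|^2+|\nabla A^n|^2)\,dx$ is bounded in $n$, and likewise for $B^n$. By Rellich's theorem, $\sum_{j>J}\E\langle A^n,e_j\rangle^2\to0$ as $J\to\infty$, uniformly in $n$. Thus $\langle A^n,B^n\rangle$ converges in law, jointly with $\langle\phi,Z^n_{s,u}\psi\rangle$, to the sum displayed in (II).

Next apply Lemma~\ref{LemVar}(ii) to the kernel of $P_k-G_\eta$, where $k/n\to\eta$. The right side of that bound tends to zero, by \eqref{llt} and the Gaussian tails of both kernels. Hence $\langle A^n,B^n\rangle$ differs by $o(1)$ in mean square from $\langle\phi,Z^n_{s,u}\psi\rangle$ with the interval $(t-\eta,t+\eta]$ switched off. By Lemma~\ref{LemVar}(i) and Fatou's lemma, the sum in (II) approximates $\cZ^r_{s,u}(\phi,\psi)$ with mean square error at most $C\sqrt\eta$.

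\medskip\noindent Part (III): No estimate above depends on where the lattice is placed in space-time, and $j_r(t)g_{t/2}(x)$ is invariant under orthogonal maps of $\R^3$. So Proposition~\ref{PropCompare} remains true when the second system is shifted in time and moved rigidly in space. Invariance under orthogonal transformations of $\R^N$ holds exactly for Gaussian disorder, and hence holds for the limit.

For a given $\beta$, we have the identity
\[
\langle\phi_\lambda,Z^n_{\lambda s,\lambda t}\psi_\lambda\rangle=\langle\phi,Z^{\lambda n}_{s,t}\psi\rangle .
\]
If $\beta$ satisfies \eqref{window} with parameter $r$ at scale $n$, then it satisfies \eqref{window} with parameter $r\sqrt\lambda$ at scale $\lambda n$. This gives the scaling relation.

\medskip\noindent Part (IV): Take $s=0$. Expand the third central moment over three chains. All terms are nonnegative. Keep only the terms in which the three chains are $c$, the concatenation of $c$ and $c'$, and $c'$. We require that $c$ lie in the time interval $[t/5,2t/5]$, that $c'$ lie in $[3t/5,4t/5]$, and that both have their endpoints in the unit ball.

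The matrix factor of such a term is $\langle\mathbf e_1^{\otimes3},\Pi_{12}\Pi_{23}\mathbf e_1^{\otimes3}\rangle=N^{-2}$. By \eqref{llt}, the factors $F$ and $H$ are bounded below, and the transition probability from $c^+$ to $c'^-$ is at least a constant times $v$. These terms therefore add up to at least a positive constant times
\[
\Big(v^2\sum_cw(c)\Big)\Big(v^2\sum_{c'}w(c')\Big).
\]
Both factors stay bounded away from zero by Lemma~\ref{LemPair}(ii). Since third moments converge, the limit has a strictly positive third cumulant.\qed

\appendix
\section{Proofs of Lemmas~\ref{LemConc} and~\ref{LemCLT}}

\begin{proof}[Proof of Lemma~\ref{LemConc}]
Let $\mu$ be $p_k$ or $\pi_k$. Then $\sup\mu\leq Ck^{-3/2}$, so Plancherel's identity gives $\int|\widehat\mu|^2\leq Ck^{-3/2}$. Here and below, integrals are over $[-\pi,\pi]^3$. On this cube we also have
\[
|\widehat\mu(\zeta)|\leq\exp\big(-c\min(1,k|\zeta|^2)\big).
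\]
For large $k$, this holds because $\mu$ dominates a fixed multiple of the uniform law on $\{0,\dots,\lfloor\sqrt k\rfloor\}^3$. For bounded $k$, it holds because the support of $\mu$ contains $0$ and generates $\Z^3$. Splitting the integral at $k|\zeta|^2=1$ gives, for $\alpha\geq2$,
\[
\int|\widehat\mu|^\alpha\leq C(\alpha k)^{-3/2}+Ce^{-c(\alpha-2)}k^{-3/2}\leq C(\alpha k)^{-3/2}.
\]
Let $L:=\sum_ik_i$. If some $k_i$ exceeds $L/2$, use the bound on $\sup\mu_i$. Otherwise, apply Fourier inversion and H\"older's inequality with exponents $L/k_i$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{LemCLT}]
Put $X:=\sum_QX_Q$ and $\chi(t):=\E e^{itX}$. Call two indices neighbors if their coordinate sets meet. Let $S_Q$ be the sum of the $X_{Q'}$ over $Q$ and its neighbors. Let $S_Q'$ be the sum over these indices and their neighbors. Then $X_Q$ is independent of $X-S_Q$, and $X_QS_Q$ is independent of $X-S_Q'$. For $0\leq t\leq1$,
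\[
\E\big[X_Qe^{itX}\big]=\E\big[X_Qe^{it(X-S_Q)}(e^{itS_Q}-1)\big]=it\,\E[X_QS_Q]\,\chi(t)+O(\epsilon_Q),
\]
where
\[
\epsilon_Q:=\E\big[|X_Q|S_Q^2\big]+\E\big[|X_QS_Q||S_Q'-S_Q|\big]+\E|X_QS_Q|\,\E|S_Q'| .
\]
To see the second equality, expand $e^{itS_Q}$ to first order, replace $X-S_Q$ by $X-S_Q'$, factor the expectation, and replace $X-S_Q'$ by $X$.

By H\"older's inequality, $\sum_Q\epsilon_Q\leq C(d_0)\sum_Q\E|X_Q|^3$. Since $\sum_Q\E[X_QS_Q]=V$, we obtain $\chi'(t)=-tV\chi(t)+O(\sum_Q\epsilon_Q)$. Integrate the derivative of $e^{t^2V/2}\chi(t)$ over $[0,1]$ to conclude.
\end{proof}

\end{document}
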